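\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\sH}{\mathsf H}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Aspherical manifolds whose $L^2$-torsion\\ has the wrong sign}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The $L^2$-torsion $\rho^{(2)}$, which goes back to Lott \cite{Lott} and Mathai
\cite{Mathai}, plays in odd dimensions the role of the Euler characteristic.
Hess and Schick \cite{HS} proved that it is nonzero and has the sign $(-1)^n$
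for every closed hyperbolic manifold of dimension $2n+1$. It was later
determined for aspherical $3$-manifolds \cite{LS} and for locally symmetric
spaces \cite{Olbrich}. L\"uck conjectured \cite[Conjecture 11.3]{Lueck} that
$$(-1)^n\rho^{(2)}(M)\ge 0$$
for every closed aspherical manifold $M$ of dimension $2n+1$.

We disprove this inequality in every odd dimension from $815$ on. The
fundamental groups of our examples are subgroups of right-angled Artin groups.
For this class of groups Choi \cite{Choi} has recently proved the Singer
conjecture, and with it the sign conjecture for the Euler characteristic. So
the even- and odd-dimensional sign conjectures part ways within one class of
groups. The dimension has not been optimized. We say nothing about the second
half of L\"uck's conjecture, which concerns negatively curved manifolds.

The closest earlier work is that of Avramidi, Okun and Schreve
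\cite{AOS1,AOS2}. For odd $p$ they built aspherical manifolds with mod $p$
homology growth outside the middle dimension. We use their octahedralized
Moore spaces and their relative barycentric subdivisions. We also rely on the
fibering theorem of Kielak \cite{Kielak} and Fisher \cite{Fisher}.

\begin{definition}
For a finite based free $\Q\Gamma$-chain complex $(C,c)$ which is $L^2$-acyclic
and of determinant class we put, following \cite[Chapter 3]{Lueck},
$$\rho^{(2)}(C)=-\sum_j(-1)^j\log{\det}_\Gamma(c_j).$$
Thus multiplication by $p$ from degree $j+1$ to degree $j$ has torsion
$(-1)^j\log p$. The $L^2$-torsion of a closed manifold is that of the cellular
chain complex of its universal covering. By \cite{BFKM} it is half the analytic
invariant used in \cite{HS}. If $\Gamma$ is residually finite, determinant class
is automatic \cite[Chapter 13]{Lueck}.
\end{definition}

\begin{theorem}\label{main}
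For every prime $p>102$ there is a closed smooth aspherical manifold $F$ of
dimension $815=2\cdot407+1$ with the following properties. Its fundamental
group embeds in a right-angled Artin group, it is $L^2$-acyclic and of
determinant class, and
$$\rho^{(2)}(F)=r\log p\qquad\text{for an integer } r>0.$$
In particular $(-1)^{407}\rho^{(2)}(F)<0$.
\end{theorem}

The manifold $F$ will be the fiber of a fibration of a finite covering of an
orbifold $M$. We assemble $M$ from reflection orbifolds $X_1$, $X_2$ and a
cobordism $X_3$ from $X_2\times X_1$ to itself. Namely, $M$ is a cyclic union of
four copies of $X_3\times X_1^3$, glued along $X_2\times X_1^4$, where the
cobordism involves each of the four factors $X_1$ once. The table lists the
degrees above the middle in which there is mod $p$ $L^2$-homology.
$$\begin{array}{l|c|l}
 & \text{dimension} & \text{degrees}\\
\hline
X_1 & 7 & 4\\
X_2 & 787 & 407,\dots,409\\
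X_3 & 795 & 410,\dots,413\\
X_2\times X_1^4 & 815 & 419,\dots,425\\
M & 816 & \text{none}\\
F & 815 & 424,\ 425,\text{ up to a small error}
\end{array}$$
Because every piece of $M$ has spare factors $X_1$, the $L^2$-torsion of $F$ is
an alternating sum of $p$-adic lengths. For $X_2\times X_1^4$ this sum is zero.
But only the top torsion class and its dual survive a trip around $M$, and they
lie in even degrees. The prime $p>102$ is fixed from now on.

\begin{definition}\label{conv}
Let $\Gamma$ be a subgroup of a right-angled Artin group and $k$ a field. Then
$\Gamma$ is bi-orderable. Let $D_{k\Gamma}$ be the division closure of $k\Gamma$
in the Malcev--Neumann skew field $k((\Gamma))$. We use the following standard
facts; see \cite{Jaikin} and \cite[Section 2]{AOS2}.

For every $\Delta\le\Gamma$, representatives of the cosets of $\Delta$ are
linearly independent over the division closure of $k\Delta$, which is
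$D_{k\Delta}$. By a theorem of Hughes this property characterizes $D_{k\Gamma}$
among the skew fields generated by $k\Gamma$. If $\Delta$ is normal with finitely
generated free abelian quotient, then $D_{k\Gamma}$ is the Ore field of the
crossed product $D_{k\Delta}*(\Gamma/\Delta)$. Homology with coefficients in
$D_{k\Gamma}$ satisfies the K\"unneth formula and Poincar\'e--Lefschetz duality.
Its dimensions are multiplicative under finite coverings, and for $k=\Q$ they are
the $L^2$-Betti numbers.

If $\Gamma$ is normal of finite index in $G$, put
$\cD=D_{k\Gamma}\otimes_{k\Gamma}kG$. For $H\le G$ put
$$h_j(H)=H_j(H;\cD),\qquad
b_j(H)=\frac{\dim_{D_{k\Gamma}}h_j(H)}{[G:\Gamma]}.$$
These numbers, and the normalized ranks of the maps induced by inclusions, do not
depend on $G$ or $\Gamma$.

For a finite flag complex $K$ let $W_K$ be the right-angled Coxeter group with
nerve $K$. Its commutator subgroup has finite index and embeds in a right-angled
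Artin group. We write $h_j(K)$ and $b_j(K)$ for $h_j(W_K)$ and $b_j(W_K)$.
Unions along full subcomplexes give amalgams, and joins give direct products.
Let $S$ be a flag PL $(d-1)$-sphere and $V$ a set of pairwise non-adjacent
vertices. Then $W_{S-V}$ acts properly and cocompactly on a contractible PL
$d$-manifold, whose boundary components are the translates of the manifolds
belonging to $\Lk v$ for $v\in V$; see \cite{Davis}.
\end{definition}

In characteristic zero the next lemma is due to Linnell, Okun and Schick
\cite{LOS}.

\begin{lemma}\label{integral}
If $\dim K<d$, then $b_j(K)\in2^{-d}\Z$ for every field $k$.
\end{lemma}

\begin{proof}
Map $W_K$ to the product of its abelianization and of the infinite dihedral
retracts $\langle u,v\rangle$, where $u,v$ run through the pairs of non-adjacent
vertices. Let $N$ be the kernel and $C$ the commutator subgroup of $W_K$. Then
$C/N$ is free abelian, so a finite subgroup $E\le W_K/N$ injects into the
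abelianization. Its image in $\langle u,v\rangle$ is trivial or generated by a
conjugate of $u$ or of $v$. Hence the coordinates of the abelianization on which
$E$ is nontrivial span a simplex, and $|E|$ divides $2^d$.

The crossed product $R=D_{kN}*(W_K/N)$ is Noetherian. The number $b_j(K)$ is the
rank of the finitely generated $R$-module $H_j(W_K;R)$ over $D_{kN}*(C/N)$,
divided by $[W_K:C]$. By Moody's theorem \cite{Moody}, $G_0(R)$ is generated by
modules induced from finite subgroups $E$. Such a module has normalized rank in
$|E|^{-1}\Z$.
\end{proof}

Deducing vanishing from integrality is an idea of Davis and Okun
\cite[Section 12]{DO}. We use it to close up a flag complex without changing the
homology in the critical degree $m+1$.

\begin{lemma}\label{closing}
Let $m\ge1$ and let the flag complex $K$ be a subcomplex of a PL triangulation
of $S^{2m}$. Then $K$ is a full subcomplex of a flag PL triangulation $S$ of
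$S^{2m}$ such that $h_j(K)\to h_j(S)$ is bijective for all $j>m$ and all fields.
The same holds for $K-V\subset S-V$, if $V$ is a set of vertices in the interior
of $K\subset S^{2m}$.
\end{lemma}

\begin{proof}
Call a sphere \emph{elementary} if it arises from the boundary of a
cross-polytope by edge subdivisions. By induction, links in elementary spheres
are elementary. An elementary $(d-1)$-sphere has $h_j=0$ for $j\ne d/2$, over
every field \cite{AOS2}.

We build $S$ from $K$ by attaching cones along full subcomplexes $B$, none of
which meets $V$. This preserves flagness. By Mayer--Vietoris, such a cone does
not change $h_j$ for $j>m$ if $h_j(B)=0$ for all $j\ge m$. We then call it
\emph{harmless}.

After one barycentric subdivision relative to $K$, the subcomplex $K$ is full.
Subdivide once more relative to $K$. The subdivided boundary of a simplex
$\sigma\not\subset K$ is the nested set complex of a flag building set, namely of
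the vertices of $\sigma$ and its faces not in $K$. So it is elementary
\cite{Volodin}. Add the barycenters of the simplices $\sigma\not\subset K$ with
$\dim\sigma<2m$ in order of increasing dimension. These cones are harmless. There
remain $2m$-dimensional holes bounded by full elementary spheres.

Call a flag PL $(2m-1)$-sphere \emph{splittable} if it is a suspension, or a join
of $m$ pentagons, or, recursively, if a full $(2m-2)$-sphere $Q$ with $h_*(Q)=0$
cuts it into two PL balls which become splittable when $Q$ is coned off. The join
with a pentagon preserves splittability.

Elementary $(2m-1)$-spheres are splittable. We use induction on $m$ and on the
number of subdivisions. Let $B'$ be obtained from $B$ by subdividing the edge
$uv$. Cutting $B'$ along $Q=\Lk_Bu$ gives $B$, and the suspension $\{u,u'\}*Q$
with the edge $uv$ subdivided. Cut the latter along $\{u,u'\}*\Lk_B(uv)$. This
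gives $\{u,u'\}*Q$, and the join of a pentagon with $\Lk_B(uv)$. All three spheres
are splittable.

A cone on $Q$ is harmless and divides a hole into two. A cone on a suspension is
harmless too. So it remains to fill a hole bounded by a join $B$ of $m$ pentagons
with a cone, say with apex $w$. Here $b_m(B)=4^{-m}$, and the other Betti numbers
vanish. Let $K'$ be the complex built so far, with $V$ deleted. Only the degree
$m+1$ is in question, and there $h_{m+1}(K')\to h_{m+1}(K'\cup w*B)$ is injective.
The double $W_{K'}*_{W_B}W_{K'}$ has index two in $W_{K'\cup w*B}$. Its
Mayer--Vietoris sequence shows that
$$\kappa=2\bigl(b_{m+1}(K'\cup w*B)-b_{m+1}(K')\bigr)$$
is the normalized dimension of a subspace of the kernel of $h_m(B)\to h_m(K')$.
This kernel lies in that of $h_m(B)\to h_m(S-w)$. Since $B$ is the link of $w$ in
the finished sphere $S$, duality shows that the latter kernel is half of $h_m(B)$.
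So $0\le\kappa\le\frac12 4^{-m}$. By Lemma \ref{integral}, $\kappa\in4^{-m}\Z$.
Hence $\kappa=0$.
\end{proof}

The octahedralization $OK$ of a flag complex $K$ has two vertices $v^\pm$ for each
vertex $v$ of $K$. It consists of the vectors of $\ell^1$-norm one in
$\R^{K^{(0)}}$ which are supported on a simplex. Put
$$\sH_j(K)=\tilde H_{j-1}(K;k),\qquad\text{so that}\qquad
\sH(K*K')=\sH(K)\otimes\sH(K').$$
For a group $H$, let $C_*(H)$ denote the chain complex of a contractible proper
$H$-complex. The following is a form of the computation of Davis and Leary
\cite{DL}.

\begin{lemma}\label{octa}
In the derived category of $\Z W_{OK}$-modules, $C_*(W_{OK})$ is an iterated
extension of $\tilde C_{*-1}(K)\otimes\Z W_{OK}$ and of shifts of the complexes
induced from $C_*(W_{O\sigma})$, for nonempty simplices $\sigma$. Moreover
$h_j(OK)\cong\sH_j(K)\otimes_k\cD$, naturally for inclusions of full subcomplexes.
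\end{lemma}

\begin{proof}
The group $W_{OK}$ is a graph product of infinite dihedral groups. So its
classifying space is the homotopy colimit of the $BW_{O\sigma}$ over the poset of
simplices, including the empty one. The empty simplex contributes the quotient
complex $\tilde C_{*-1}(K)\otimes\Z W_{OK}$. The other groups $W_{O\sigma}$ are
infinite and virtually abelian, so they have $h_*=0$.
\end{proof}

Let $P$ be a flag triangulation of the Moore space $S^2\cup_pD^3$ in which $S^2$
is a full subcomplex. If $k$ has characteristic $p$, then $\sH(P)$ has a basis
consisting of $y$ in degree $3$ and $x$ in degree $4$. Otherwise $\sH(P)=0$.

\begin{lemma}\label{block}
There is a flag PL $6$-sphere $S_1$ containing $OP$ as a full subcomplex such that
$h_*(OP)\to h_*(S_1)$ is bijective over every field.
\end{lemma}

\begin{proof}
Since $H_3(P;\F_2)=0$, there is a PL embedding of $OP$ in $\R^6$ \cite{ADOS}. Its
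Gauss map is a $\Z/2$-map from the $6$-dimensional deleted product of $OP$ to
$S^5$. Compose it with an odd self-map of $S^5$ of degree $p$. The pullback of the
fundamental class is now zero mod $p$.

Choose integral cochains $u\in C^2(P)$ and $w\in C^3(P)$ with $\delta u=pw$ which
generate $\tilde H^*(P;\F_p)$. Then $u\times w+w\times u$ is a cocycle on
$P\times P$ which is invariant under the flip. Pull it back to the deleted product
of $OP$. The antipodal map of $S^5$ preserves orientation, so we can alter our
$\Z/2$-map by this difference cocycle. By Weber's theorem \cite{Weber}, which
applies since $2\cdot6\ge3(3+1)$, the new map is equivariantly homotopic to the
Gauss map of a PL embedding $OP\subset\R^6\subset S^6$.

A choice $\epsilon$ of one sign for each vertex of $P$ gives disjoint copies
$P^\epsilon$ and $P^{-\epsilon}$ in $OP$. By construction, the cycle $y$ in
$P^\epsilon$ and the cycle $x$ in $P^{-\epsilon}$ have nonzero linking number mod
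$p$, for every $\epsilon$.

In codimension at least three, a PL embedded complex extends to a triangulation of
the ambient sphere without being subdivided. This is a result of Akin; see
\cite[Proposition 2.2]{ADOS}. Let $S_1$ be given by Lemma \ref{closing}. Then
$h_j(OP)\to h_j(S_1)$ is bijective for $j\ge4$, and $b_j(S_1)=b_{7-j}(S_1)$. So it
only remains to show that for $k=\F_p$ the image in $h_3(S_1)$ has normalized
dimension at least one.

Let $\Sigma$ be the cubical Davis manifold of $W=W_{S_1}$, and let $C=[W,W]$. Each
retraction $W\to\langle v^+,v^-\rangle$ gives a map from $\Sigma$ to a line. Their
sum is a height function $\eta$ as in \cite{BB}, equivariant for a character
$\chi\colon C\to\Z$. At a vertex $a$ the ascending and the descending edges span
$P^\epsilon$ and $P^{-\epsilon}$ for some $\epsilon$. Let $y_a$ be the infinite
ascending cone on $y$ at $a$, and let $x_a$ be the descending cone on $x$. These are
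locally finite mod $p$ cycles of dimensions $3$ and $4$. They are sums of orthants
in a translate of the Davis complex of $OP$.

The $y_a$ are cycles, and intersection with the $x_b$ defines cocycles, with
coefficients in the Novikov ring of $(C,\chi)$. Let $a,b$ run through
representatives of the $[W:C]$ orbits of vertices. The evaluation matrix has entries
$\sum_{g\in C}(y_a\cdot gx_b)g$. If $\eta(gb)\le\eta(a)$, the cycles $y_a$ and
$gx_b$ are disjoint unless $gb=a$. In that case their intersection number is the
linking number above. So the matrix is invertible. The Novikov ring and $D_{\F_pC}$
both lie in the skew field $D_{\F_p\ker\chi}((t))$, and over this skew field the
classes $y_a$ are linearly independent. This proves the claim.
\end{proof}

From now on $k=\F_p$, unless stated otherwise. We need flag models for bundles. Let
a finite group $\Pi$ act simplicially on a flag complex $J$, and freely on a finely
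subdivided finite complex $E$. For each simplex $\beta$ of $E$ choose a total order
$\le_\beta$ on the vertices of $J$, equivariantly. Let $\tilde J_E$ be the flag
complex whose vertices are the pairs $(v,\beta)$. Two distinct pairs $(v,\beta)$ and
$(v',\beta')$ are adjacent if $v,v'$ are equal or adjacent and, after possibly
interchanging the pairs,
$$\beta=\beta',\qquad\text{or}\qquad \beta\subsetneq\beta'\text{ and }v\le_\beta v'.$$
Put $J_E=\tilde J_E/\Pi$. This is a flag complex because $E$ is finely subdivided.

\begin{lemma}\label{bundle}
The two projections give a PL homeomorphism $\tilde J_E\to J\times E$. A simplex of
$\tilde J_E$ has at most $\dim E$ more vertices than its image in $J$.
\end{lemma}

\begin{proof}
A simplex consists of a chain $\beta_0\subsetneq\dots\subsetneq\beta_l$ and of sets
$\sigma_i$ spanning together a simplex of $J$, such that
$\sigma_i\le_{\beta_i}\sigma_j$ elementwise for $i<j$. A point is a probability
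measure on such a simplex, and the map takes its two marginals. Given the marginals,
the part over $\beta_0$ must be the $\le_{\beta_0}$-lowest portion of the first
marginal that has the prescribed mass. The part over $\beta_1$ must be the
$\le_{\beta_1}$-lowest portion of the rest, and so on. So the map is bijective. Each
$\sigma_i$ meets $\bigcup_{j>i}\sigma_j$ in at most one vertex, which gives the
second claim.
\end{proof}

\begin{lemma}\label{complexes}
There are flag complexes $L$ and $L'$ with the following properties.
\begin{enumerate}
\item[(a)] $\sH_j(L)=0$ unless $j\le6$ or $407\le j\le409$, and $\sH_{409}(L)$ is
one-dimensional.
\item[(b)] $L'$ contains two disjoint full subcomplexes $(L*P)_\pm$. The inclusion of
$(L*P)_+$ is bijective on $\sH_j$ for $j\ge20$. Hence the inclusion of $(L*P)_-$
defines an endomorphism $f$ of $\sH_{\ge20}(L*P)$.
\item[(c)] The map $f$ annihilates $\sH_{\ge407}(L)\otimes y$. It is zero in degree
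$411$ and nonzero in degree $413$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $J_0=S^0*P^{*101}$ and $J=J_0*P$. The groups $\Pi_0=\Z/2\times\mathfrak S_{101}$
and $\Pi=\Z/2\times\mathfrak S_{102}$ act on $J_0$ and $J$, by flipping $S^0$ and
permuting the factors $P$. Their orders are prime to $p$. Let
$\varepsilon\colon\Pi\to\{\pm1\}$ be the first projection, and put
$$\nu=\sum_{g\in\Pi}\varepsilon(g)g,\quad\nu_0=\sum_{g\in\Pi_0}\varepsilon(g)g,\quad
\alpha=|\Pi|-\nu,\quad\alpha_0=|\Pi_0|-\nu_0.$$
The central element $\nu$ annihilates $\alpha$ and $\alpha_0$.

Let $E_*$ be the product of the antipodal $S^3$ and a Cayley $2$-complex of
$\mathfrak S_{102}$. It is a simply connected free $\Pi$-complex of dimension $5$. For
$a\in\Z\Pi$ form $E(a)$ from $E_*$ by wedging on one free orbit of $3$-spheres and
attaching one free orbit of $4$-cells along $a$. Because $\alpha\nu=\nu\alpha_0=0$,
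there are $\Pi$-maps $g_\pm\colon E(\alpha)\to E(\alpha_0)$ which are the identity on
$E_*$, such that $g_-$ is given by $\nu$ on both orbits of new cells, while $g_+$ is
given by $\nu$ on the $4$-cells and by $0$ on the $3$-cells.

Let $E_0\subset E(\alpha_0)$ be the $\Pi_0$-subcomplex consisting of $E_*$ and one
$\Pi_0$-orbit of each kind of new cell. Put $\hat E=\Pi\times_{\Pi_0}E_0$. Let $E$ be
the union of the mapping cylinders of
$$\hat E\longrightarrow E(\alpha_0)\xleftarrow{\ g_-\ }E(\alpha)
\xrightarrow{\ g_+\ }E(\alpha_0)\longleftarrow\hat E.$$
We realize $E$ as a finely subdivided $6$-dimensional simplicial complex whose two
ends are isomorphic subcomplexes. We use the same orders $\le_\beta$ on both ends.
Over $E_0$ we let the vertices of the last factor $P$ come last, in one fixed order.
Put $L=(J_0)_{E_0}$, formed with the group $\Pi_0$. Then $J_E$ contains two full copies
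of $J_{\hat E}=(J\times E_0)/\Pi_0$, and each contains a full copy $L_\pm$ of $L$.

We compute homology in high degrees, where the homology of the base does not
contribute. Put $V=\sH(J)$ and $V_0=\sH(J_0)$. The central $\Z/2$ acts by $-1$ on $V$
and $V_0$, and trivially on $H_*(E_*)$. So the high homology of the bundle over $E(a)$
is that of the complex $a\colon V\to V$, shifted by $4$ and $3$. For $a=\alpha$ we get
two copies of $V\nu$. For $a=\alpha_0$, and also for $J_{\hat E}$, we get two copies of
$V\nu_0=V_0\nu_0\otimes\sH(P)$. For $L$ we get two copies of $V_0\nu_0$. Up to a unit,
$g_-$ induces the inclusion $V\nu\subset V\nu_0$ on both copies. The map $g_+$ induces
it on the copy shifted by $4$ and is zero on the other one.

Since $x$ is even and $y$ is odd, the symmetric tensors $V\nu$ have the basis
$$x\otimes\dots\otimes x,\qquad
\sum x\otimes\dots\otimes y\otimes\dots\otimes x,$$
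where we omit the generator of $\sH_1(S^0)$. The degrees are $409$ and $408$. Likewise
$V_0\nu_0$ has a basis in the degrees $405$ and $404$. This proves (a). It also shows
that
\begin{equation}\label{sym}
V\nu\longrightarrow V_0\nu_0\otimes\bigl(\sH(P)/\langle y\rangle\bigr)
\quad\text{is bijective.}
\end{equation}

Let $c\colon J_{\hat E}\to L*P$ be the identity on $L$ and send $(v,\beta)$ to $v$ for
$v\in P$. The preimage of a point of $L$ is a point. The preimage of a point in the
interior of a join line is the cone $\{\beta'\supset\beta\}$, where $\beta$ is the
largest simplex of $E_0$ in the support of its $L$-coordinate. So $c$ is a homology
equivalence relative to $P\times E_0/\Pi_0\to P$, and it is bijective on high homology.
The same holds with the last factor $P$ replaced by $S^2$. Thus $c$ carries the two
copies of $V_0\nu_0\otimes y$ onto $\sH_{\ge407}(L)\otimes y$.

At each end of $J_E$ add new vertices $\bar v$, for $v\in P$, spanning a copy $P_\pm$ of
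$P$. Join $\bar v$ to all of $L_\pm$. Join it also to those vertices $(v',\beta)$ of
$J_{\hat E}$ for which $v'\in P$ is equal or adjacent to $v$ and $v\le v'$. Take the
resulting flag complex. In the union of $J_{\hat E}$ and $L*P$, delete the vertices
$(v',\beta)$ with $v'\in P$ in increasing order of $v'$. At each step the link is a cone
with apex $\bar v'$. So this union deformation retracts onto $L*P$, and the retraction
restricts to $c$.

Finally let $\bar P$ be $P$ with a cone on $S^2$, so that
$\sH(\bar P)=\sH(P)/\langle y\rangle$. Enlarge $(L*P)_-$ to $L*\bar P_-$, and call the
result $L'$. In high degrees $L'$ has the homology of the homotopy pushout of
$$L*\bar P\longleftarrow J_{E(\alpha)}\longrightarrow L*P.$$
By \eqref{sym} the left map is bijective there, which gives (b). The map $f$ is the
projection to $\sH(L*\bar P)$, followed by the inverse of the left map and then by the
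right map. The class of $J_{E(\alpha)}$ in degree $411$ lies in the copy shifted by $3$,
and the class in degree $413$ lies in the copy shifted by $4$. This gives (c).
\end{proof}

\begin{lemma}\label{spheres}
There are flag PL spheres $S_2$ and $S_3$, of dimensions $786$ and $794$, containing $OL$
and $OL'$ as full subcomplexes, with the following properties. The sphere $S_3$ has two
non-adjacent vertices $v_\pm$ whose links are disjoint copies of $S_2*S_1$. They meet
$OL'$ in $O(L*P)_\pm$, and no edge joins the two copies of $S_1$. With
$Z=S_3-\{v_-,v_+\}$, the maps
$$h_j(OL)\to h_j(S_2)\qquad\text{and}\qquad h_j(OL')\to h_j(Z)$$
are bijective for $j\ge386$.
\end{lemma}

\begin{proof}
The embedding $OP\subset S^6$ gives a PL $\Pi$-embedding of the cone on $OJ$ in the
permutation representation $\R^2\oplus(\R^7)^{102}=\R^{716}$.

Let $z=(z_{v,\beta})$ be a point of $O\tilde J_E$. Let $\beta(z)\in E$ be the second
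marginal of $|z|$, and put
\begin{gather*}
\bar z_v=\sum_\beta z_{v,\beta},\qquad
m_v=\min\Bigl(\sum_\beta z_{v,\beta}^+,\ \sum_\beta z_{v,\beta}^-\Bigr),\\
d_{v,\beta}=\operatorname{sign}(z_{v,\beta})\min(|z_{v,\beta}|,m_v).
\end{gather*}
Let $\theta(z)$ be the mass of $|z|$ on the vertices that do not lie over $L_\pm$. These
functions are PL and equivariant, and $\bar z$ lies in the cone on $OJ$. They determine
$z$. Indeed $\sum_\beta|z_{v,\beta}|=|\bar z_v|+2m_v$, so they determine $|z|$ by Lemma
\ref{bundle}. The signs are given by $\bar z_v$ if $m_v=0$, and by $d_{v,\beta}$ otherwise.

By Lemma \ref{bundle}, at most $6$ of the $m_v$ and at most $12$ of the $d_{v,\beta}$ are
nonzero. So the image of $(\beta,m,d,\theta)$, divided by $\Pi$, is a polyhedron $\Omega$
of dimension at most $25$. The images $\Omega_\pm$ of $OL_\pm$ are two disjoint copies of
one polyhedron $\Omega_0$. Because of the coordinate $\theta$, their preimages are exactly
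$OL_\pm$.

Choose a PL $\Pi$-map from $E$ to a finite $5$-connected free $\Pi$-complex $Y$ of
dimension $6$, the same on both ends. The vector bundle $(\R^{716}\times Y)/\Pi$ embeds in
the trivial bundle of rank $722$, and $Y/\Pi$ embeds in $\R^{13}$. Secant approximation
\cite{Munkres} gives a PL embedding of any compact part of the total space in $\R^{735}$.
Altogether we obtain PL embeddings
$$OJ_E\longrightarrow D^{735}\times\Omega\longrightarrow S^{734}*\Omega.$$
The image misses $S^{734}$, and the restrictions to $OL_-$ and $OL_+$ agree.

Embed $\Omega_0$ in $S^{51}$. This embeds $OL$ in $S^{734}*S^{51}=S^{786}$, in codimension
more than three. Akin's result and Lemma \ref{closing} give $S_2$. The map
$h_j(OL)\to h_j(S_2)$ is bijective for $j\ge394$. By Lemmas \ref{octa} and
\ref{complexes} and duality, both sides vanish for $381\le j\le406$. So the map is
bijective for $j\ge381$. By Lemma \ref{block}, $h_j(O(L*P))\to h_j(S_2*S_1)$ is then
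bijective for $j\ge385$.

The polyhedron $\Omega*O(\bar P_-\sqcup P_+)$ has dimension at most $29$. By general
position it embeds in $S^{58}\times[0,1]$ so that the part in the boundary consists of the
two copies $\Omega_\pm*OP_\pm$ of $\Omega_0*OP\subset S^{51}*S^6$. Complete the cylinder
to $S^{59}$ with two balls $D_\pm$. Since $L'\subset J_E*(\bar P_-\sqcup P_+)$, we get an
embedding of $OL'$ in $S^{734}*S^{59}=S^{794}$ which misses $S^{734}$. It meets the ball
$S^{734}*D_\pm$ exactly in $O(L*P)_\pm$. This lies in the boundary $S^{786}*S^6$, embedded
by the join of the embeddings of $OL$ and $OP$. Shrink the two balls near $S^{734}$ to
make them disjoint, and identify them with cones on $S_2*S_1$. We have then PL embedded
the flag complex
$$K=(v_-*S_2*S_1)\cup OL'\cup(v_+*S_2*S_1)$$
in $S^{794}$. A complex which PL embeds in a PL manifold is a subcomplex of some
triangulation of that manifold \cite{AP}. So Lemma \ref{closing} applies, and it gives
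$S_3$.

By Mayer--Vietoris and Lemma \ref{closing}, the maps
$$h_j(OL')\to h_j(K-\{v_\pm\})\to h_j(Z)$$
are bijective for $j\ge398$. In particular $h_j(Z)=0$ for $398\le j\le409$. The links of
$v_\pm$ have $h_j=0$ for $385\le j\le409$. Duality in dimension $795$ gives $h_j(Z)=0$ for
$386\le j\le397$. The groups $h_j(OL')$ vanish in this range as well.
\end{proof}

Put $W=W_{S_1}$, and let $W^{(1)},\dots,W^{(4)}$ be copies of it. Let $G$ be the
fundamental group of the following cycle of four groups. All edge groups are
$W_{S_2}\times W^{(1)}\times\dots\times W^{(4)}$. The $i$-th vertex group is
$$W_Z\times\prod_{j\ne i}W^{(j)}.$$
The incoming and the outgoing edge group are included by identifying
$W_{S_2}\times W^{(i)}$ with the groups of $\Lk v_-$ and $\Lk v_+$. Let $s\in G$ be the
stable letter, and let $\phi\colon G\to\Z$ send $s$ to $1$ and the vertex groups to $0$.
Gluing the manifolds of Definition \ref{conv} along the Bass--Serre tree gives a
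contractible PL manifold $\tilde M$ of dimension $816$, with a proper cocompact action of
$G$.

There is a homomorphism $\pi\colon G\to W^4$. It is the identity on the factors $W^{(j)}$
and trivial on $s$. On the factor $W_Z$ of the $i$-th vertex group it sends both copies of
$S_1$ identically to $W^{(i)}$, and all other generators to $1$.

\begin{lemma}\label{group}
The group $G$ has a normal subgroup $G_1$ of finite index which is RFRS, embeds in a
right-angled Artin group, and meets each vertex group inside its commutator subgroup, such
that $\tilde M/G_1$ is orientable and smoothable. Moreover $h_*(G)=0$.
\end{lemma}

\begin{proof}
The cube complex dual to the chambers of $\tilde M$ has the flag links $S_3*S_1^{*3}$, so
it is CAT(0). The quotient $\tilde M/\ker\phi$ is an infinite chain of chambers. Each of
its facets meets at most five consecutive chambers. Label the edges of the cube complex by
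the corresponding facets of this chain, including those between consecutive chambers,
modulo a shift by a large power $s^l$. Let $\Delta$ be the flag complex on the labels in
which two labels are adjacent if they occur in a common square. Consecutive chambers are
glued along full subcomplexes of their nerves. So every link maps isomorphically onto a
full subcomplex of $\Delta$. The labels therefore define a local isometry, hence a convex
embedding, into the Davis complex of $W_\Delta$. This embeds $\phi^{-1}(l\Z)$ in
$W_\Delta$, with the four vertex groups as special subgroups.

Right-angled Coxeter groups are virtually RFRS \cite{Agol}. So a small enough subgroup of
finite index in $G\cap[W_\Delta,W_\Delta]$ has the required algebraic properties. Being
virtually compact special, $G$ is good in the sense of Serre \cite{Schreve}. Thus
cohomology classes of positive degree with finite coefficients die in finite coverings.
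The groups $\pi_j(PL/O)$ are finite. So the successive obstructions to smoothing
\cite{HM} vanish after a further finite covering.

Let $j\ge402$. By Lemmas \ref{octa}, \ref{block} and \ref{spheres}, we have
$h_j=\sH_j(L*P^{*4})\otimes\cD$ for each edge group. By Lemma \ref{complexes} the outgoing
edge group has the same $h_j$ as the $i$-th vertex group. The incoming one maps by
$f_i\otimes\id$, where $f_i$ is $f$ acting on $L$ and the $i$-th factor $P$. So the
Mayer--Vietoris map of $G$ in degree $j$ has the form $\partial_+-\partial_-$ with
$\partial_+$ invertible. Elimination around the cycle reduces
$1-\partial_+^{-1}\partial_-$ to
\begin{equation}\label{pencil}
1-\Phi_j\otimes s^{\pm1}\quad\text{on}\quad\sH_j(L*P^{*4})\otimes\cD,\qquad
\Phi=f_4f_3f_2f_1.
\end{equation}
This is invertible, since the nonzero elements of $\F_p[s]$ are units in $\cD$. Hence
$h_j(G)=0$ for $j\ge403$, and for all $j$ by duality.
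\end{proof}

The map $\Phi$ annihilates every tensor which has $y$ in some factor $i$, since $f_i$ does
so and the other three maps leave that factor alone. The remaining tensors, in
$\sH_{\ge407}(L)\otimes x^{\otimes4}$, have degrees $423$, $424$ and $425$. So Lemma
\ref{complexes} gives
\begin{equation}\label{Phi}
\Phi_j=0\ \text{ for } j\ge402,\ j\ne424,425,\qquad \Phi_{425}\in\F_p^\times.
\end{equation}

We turn to fibering. For a ring $A$ and a character $\psi\colon H\to\R$, the Novikov ring
consists of the formal sums over $H$ with finitely many terms in each set $\{\psi\le c\}$.
Call a finite free $\Z H$-complex \emph{$(A,\psi)$-acyclic} if it is acyclic over the
Novikov rings of $AH$ for both $\psi$ and $-\psi$. This is an open condition on $\psi$, and
it passes to subgroups of finite index. We use two theorems.

The first is due to Sikorav; see \cite[Section 5]{Fisher}. If $H$ has a finite classifying
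space and $\psi$ is a nonzero rational character, then $\ker\psi$ is of type $FP$ over $A$
if and only if $C_*(H)$ is $(A,\psi)$-acyclic.

The second is due to Kielak and Fisher \cite[Theorem 5.2]{Kielak},
\cite[Theorem 5.2]{Fisher}. Let $H$ be finitely generated and RFRS, and let a finite free
complex be acyclic over $D_{kH}$. Then there is $H'\le H$ of finite index such that every
class in $H^1(H;\R)$ is a limit of classes $\psi\in H^1(H';\R)$ for which the complex is
$(k,\psi)$-acyclic.

By Lemma \ref{octa}, $C_*(W)$ is an iterated extension of
$C_P=\tilde C_{*-1}(P)\otimes\Z W$, of the relative complex $C_*(W,W_{OP})$, and of shifts
of complexes induced from the groups $W_{O\sigma}$. Let $T$ be the direct sum of all these
complexes except $C_P$. It is a complex of $\Z W$-modules, finite and free over $[W,W]$. By
Lemma \ref{block} it is acyclic over $D_{k[W,W]}$ for every field $k$.

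\begin{lemma}\label{novikov}
There are a normal subgroup $W^\circ\le[W,W]$ of finite index in $W$, a nonzero character
$\chi\colon W^\circ\to\Q$ and an integer $\lambda>0$ such that $T\otimes T$ is
$(\Z,\chi'\oplus\lambda\chi'')$-acyclic for all $W$-conjugates $\chi',\chi''$ of $\chi$.
\end{lemma}

\begin{proof}
By Kielak--Fisher we can choose $W^\circ$ and $\chi$ so that $T$ is $(\Q,\chi)$-acyclic.
Truncating a chain contraction shows that $T$ is $(\Z[1/n],\chi)$-acyclic for some $n$. Now
shrink $W^\circ$ and perturb $\chi$ once for each prime $\ell\mid n$. We achieve that $T$
is also $(\F_\ell,\chi)$-acyclic for these primes. Both properties hold for the conjugates
of $\chi$, since $T$ is defined over $W$.

By the first property, some power $N$ of $n$ is homotopic on $T$ to a chain map $B$ over
$\Z W^\circ$ whose entries are supported in $\{\chi''>0\}$. By the second, multiplication
by $N$ has a homotopy inverse $B'$ over the integral Novikov ring of $\chi'$. On
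$T\otimes T$ we obtain
$$\id\simeq NB'\otimes\id=B'\otimes N\simeq B'\otimes B.$$
For large $\lambda$ the entries of $B'\otimes B$ are supported where
$\chi'\oplus\lambda\chi''$ is positive. Then $\id-B'\otimes B$ is a null-homotopic
automorphism, and the complex is acyclic. The same argument applies with both signs
reversed.
\end{proof}

Shrink $G_1$ so that $\pi(G_1)\subset(W^\circ)^4$. Let $\psi_0$ be the pullback to $G_1$ of
$\chi\oplus\lambda\chi\oplus\chi\oplus\lambda\chi$. Let $\omega$ be a vertex or an edge of
the Bass--Serre tree. Its stabilizer has at least three of the four direct factors
$W^{(j)}$, up to conjugacy. So we can write it as
$$G_\omega=Y_\omega\times H_\omega,$$
where $H_\omega$ is conjugate to $W^{(i)}\times W^{(j)}$ with $i$ odd and $j$ even, and
$Y_\omega$ is a right-angled Coxeter group with a direct factor $W$.

Multiplication by $p$ is null-homotopic on $C_P$. The complex $C_*(H_\omega)$ is an
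iterated extension of complexes having a tensor factor $C_P$ and of direct summands of
$T\otimes T$. Hence there is a constant $e$ with the following property.

\medskip\noindent
$(*)$\quad Let $\Delta\le G_1$ and let $R$ be a $\Delta$-module. If $T\otimes T$,
restricted to $\Delta\cap H_\omega$, is acyclic with coefficients in $R$, then $p^e$
annihilates $H_*(\Delta\cap H_\omega;R)$. If this holds for all $\omega$, then $p^e$
annihilates $H_*(\Delta;R)$.
\medskip

For the second assertion note that $(\Delta\cap G_\omega)/(\Delta\cap H_\omega)$ is a
torsion-free subgroup of $Y_\omega$, so its cohomological dimension is bounded. Apply the
Hochschild--Serre spectral sequence, and then the Mayer--Vietoris sequence of the tree.

\begin{lemma}\label{fiber}
There are a subgroup $G'\le G_1$, normal of finite index in $G$, and for each $\mu>0$ a
rational character $\psi$ of $G'$, such that $\psi-\mu\phi$ is bounded independently of
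$\mu$ and $\Gamma=\ker\psi$ is the fundamental group of a closed orientable smooth
aspherical $815$-manifold $F$.
\end{lemma}

\begin{proof}
By Lemma \ref{group} we can apply Kielak--Fisher to $G_1$ over $\F_p$. Let $G'$ be the
normal core of the resulting subgroup. Choose a rational $\psi$ in a fixed small
neighborhood of $\mu\phi+\psi_0$ such that $C_*(G')$ is $(\F_p,\psi)$-acyclic. The
character $\phi$ vanishes on all $G_\omega$, and there are finitely many $G'$-orbits of
$\omega$. So if the neighborhood is small enough, $\psi$ is nontrivial on the conjugates of
the factors $W^{(j)}$ in each $G_\omega$, and by Lemma \ref{novikov} the complex
$T\otimes T$ is $(\Z,\psi)$-acyclic over each $G'\cap H_\omega$.

By $(*)$ the integral Novikov homology of $G'$ for $\pm\psi$ is annihilated by $p^e$. It is
also $p$-divisible, because the mod $p$ Novikov homology vanishes. So it is zero, and
$\Gamma$ is of type $FP$ over $\Z$.

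The group $\Gamma$ acts cocompactly on the tree, since $\psi$ is nontrivial on all
stabilizers. Each $\Gamma\cap G_\omega$ is commensurable with the kernel of a character on
a product of three finitely presented groups which is nontrivial on all three. Such a
kernel virtually surjects onto each pair of factors, so it is finitely presented
\cite{BHMS}. Hence $\Gamma$ is finitely presented, and $\tilde M/\Gamma$ is finitely
dominated.

The Farrell--Jones conjecture holds for subgroups of CAT(0) groups \cite{BL}, so the
Whitehead group of $G'$ vanishes. By the fibering theorem of Farrell and Siebenmann
\cite{Farrell,Siebenmann}, the smooth manifold $\tilde M/G'$ fibers over the circle, with
fiber $F\simeq\tilde M/\Gamma$.
\end{proof}

Order $\Gamma$, and let $R=\varprojlim_l(\Z/p^l)((\Gamma))$. This is a noncommutative
discrete valuation ring with central uniformizer $p$ and residue skew field
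$\F_p((\Gamma))$. Put $Q=R[1/p]$. For a subgroup of $\Gamma$, the elements of $Q$ supported
in it form a skew subfield, over which coset representatives are linearly independent. So
the division closure of $\Q\Gamma$ in $Q$ is $D_{\Q\Gamma}$. Therefore a finite complex is
acyclic over $Q$ if and only if it is $L^2$-acyclic.

\begin{lemma}\label{formula}
The modules $H_j(\Gamma;R)$ are annihilated by $p^e$. The manifold $F$ is $L^2$-acyclic,
and
$$\rho^{(2)}(F)=\log p\cdot\sum_j(-1)^j\length H_j(\Gamma;R).$$
\end{lemma}

\begin{proof}
Put $N_\omega=\Gamma\cap H_\omega$. We claim that $T\otimes T$ is acyclic over
$D_{kN_\omega}$ for every field $k$. We may replace $G'\cap H_\omega$ by a product subgroup
$W_1\times W_2$ of finite index. Put $N_i=W_i\cap\Gamma$. The homology of $T$ with
coefficients in $D_{kN_i}*\Z$ is a finitely generated torsion module, so it is
finite-dimensional over $D_{kN_i}$. By the K\"unneth formula, $T\otimes T$ restricted to
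$N_1\times N_2$ has finite-dimensional homology over $D_{k[N_1\times N_2]}$. The quotient
$N_\omega/(N_1\times N_2)$ is infinite cyclic, so this homology dies in the Ore
localization $D_{kN_\omega}$. This proves the claim.

The module $R/p^l$ is filtered by copies of $\F_p((\Gamma))$. So $(*)$ shows that $p^e$
annihilates $H_*(\Gamma;R/p^l)$ for all $l$. Since $H_*(\Gamma;R)$ is finitely generated,
$p^e$ annihilates it as well. Hence $F$ is $L^2$-acyclic. By the claim for $k=\Q$ and by
$(*)$, each $N_\omega$ is $L^2$-acyclic too.

Put $A=\Z[1/p]$. For a finite based free $A\Gamma$-complex $C$ which is $L^2$-acyclic, let
$\rho_p(C)\in\Z$ be the valuation of the Dieudonn\'e determinant of its torsion over $Q$.
We normalize it so that multiplication by $p$ from degree $1$ to degree $0$ has $\rho_p=1$.
If $C$ is defined over $\Z\Gamma$, then $\rho_p(C)$ is the alternating sum of the lengths
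of its homology over $R$. Put
$$\delta(C)=\rho^{(2)}(C)-\rho_p(C)\log p.$$
This is additive in based short exact sequences \cite[Theorem 3.35]{Lueck}. By \cite{BL},
$\tilde K_0(A\Delta)=0$ for $\Delta\le\Gamma$, and $K_1(A\Gamma)$ is generated by $\pm1$,
$p$ and the elements of $\Gamma$. On these generators the logarithm of the
Fuglede--Kadison determinant is $\log p$ times the valuation. So $\delta$ is an invariant
of chain homotopy type over $A\Gamma$. For an $L^2$-acyclic subgroup $\Delta\le\Gamma$ of
type $FP$ over $A$, we can thus define $\delta(\Delta)$ by inducing any finite free
resolution of $A$ to $\Gamma$. We must show that $\delta(\Gamma)=0$.

By $(*)$ the complex $C_*(G'\cap H_\omega)$ is $(A,\psi)$-acyclic. So $N_\omega$ is of type
$FP$ over $A$, and $\delta(N_\omega)$ is defined. The group $\Gamma\cap G_\omega$ acts on
the Davis complex of $Y_\omega$ through a torsion-free subgroup $Y'$ of finite index, and
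all cell stabilizers equal $N_\omega$. Filtering by cells gives
$$\delta(\Gamma\cap G_\omega)=\chi(Y')\,\delta(N_\omega).$$
The Euler characteristic $\chi(Y')$ is zero, because the direct factor $W$ of $Y_\omega$
acts on an odd-dimensional manifold. Finally, $\delta(\Gamma)$ is an alternating sum of
these numbers over the finitely many $\Gamma$-orbits of vertices and edges of the tree.
\end{proof}

\begin{lemma}\label{sign}
If $\mu$ is large enough, then $\sum_j(-1)^j\length H_j(\Gamma;R)>0$.
\end{lemma}

\begin{proof}
Let $\psi(G')=\tau\Z$ with $\tau>0$. We write $O(1)$ for quantities bounded independently
of $\mu$. The twisted Laurent ring $\Lambda=D_{\F_p\Gamma}[t^{\pm1}]$ is a principal ideal
domain with Ore field $D=D_{\F_pG'}$. For a finitely generated $\Lambda$-module, call
$\tau$ times the $D_{\F_p\Gamma}$-dimension of its torsion submodule its \emph{size}. Since
$H_j(G';\Lambda)=H_j(\Gamma;D_{\F_p\Gamma})$, this module has size $\tau b_j(\Gamma)$.

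We use two facts. First, the size of the cokernel of a square matrix over $\Lambda$ which
is invertible over $D$ is $\deg_\psi$ of its Dieudonn\'e determinant, where $\deg_\psi$ is
$\tau$ times the degree in $t$ \cite{Friedl}. Second, the homology over $\Lambda$ of a
fixed finite free complex over some $G'\cap G_\omega$ has size $O(1)$. Indeed, $\psi$ is
bounded on the supports of the differentials, so all exponents of $t$ are at most
$O(1)/\tau$ in absolute value, and \cite[Proposition 9.1]{Harvey} applies.

For $j\ge402$ consider the Mayer--Vietoris map
$$\partial_+-\partial_-\colon\mathcal E_j\longrightarrow\mathcal V_j$$
of the action of $G'$ on the tree, with coefficients in $\Lambda$. Here $\mathcal E_j$ and
$\mathcal V_j$ are the sums of the homology modules of the edge and vertex stabilizers. By
the second fact they have size $O(1)$. Both $\partial_+$ and $\partial_+-\partial_-$ become
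bijective over $D$, by the proof of Lemma \ref{group}. So their kernels are torsion modules
of size $O(1)$. The cokernel of $\partial_+$ is a torsion module. It embeds in the homology
of the vertex stabilizers relative to their outgoing edge stabilizers, so it also has size
$O(1)$. Divide $\mathcal E_j$ and $\mathcal V_j$ by their torsion and apply the first fact.
With \eqref{pencil} we obtain, for $j\ge403$,
$$\tau b_j(\Gamma)=\deg_\psi\det(1-\partial_+^{-1}\partial_-)+O(1)
=\deg_\psi\det(1-\Phi_j\otimes s^{\pm1})+O(1).$$
By \eqref{Phi} this is $O(1)$ unless $j=424$ or $j=425$. For $j=425$, note that $s$ acts on
$\cD=D\otimes_{\F_pG'}\F_pG$ by a monomial matrix. A cycle of length $l$ contributes a
factor $1-cg$ to the determinant, where $c\in\F_p^\times$ and $g\in G'$ is conjugate to
$s^{\pm l}$. Therefore
$$\tau b_{425}(\Gamma)=[G:G']\,\mu+O(1).$$
Duality on $F$ gives $b_j(\Gamma)=b_{815-j}(\Gamma)$. So $\tau b_j(\Gamma)=O(1)$ for all
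$j\notin\{390,391,424,425\}$.

Let $n_j$ be the number of cyclic summands of $H_j(\Gamma;R)$. The universal coefficient
theorem gives $b_j(\Gamma)=n_j+n_{j-1}$. If $j$ is odd, then at least one of $j$ and $j+1$
is not among the four exceptional degrees, so $\tau n_j=O(1)$. In particular
$\tau n_{424}=[G:G']\mu+O(1)$. By Lemma \ref{formula} every cyclic summand has length at
most $e$. Hence
$$\tau\sum_j(-1)^j\length H_j(\Gamma;R)\ \ge\ \tau n_{424}-e\sum_{j\text{ odd}}\tau n_j
\ =\ [G:G']\,\mu+O(1),$$
which is positive for large $\mu$. Together with Lemmas \ref{group}, \ref{fiber} and
\ref{formula}, this completes the proof of Theorem \ref{main}.
\end{proof}

\begin{proposition}
For every $n\ge407$ there is a closed smooth aspherical manifold of dimension $2n+1$ which
is $L^2$-acyclic and of determinant class, whose fundamental group embeds in a right-angled
Artin group, and for which $(-1)^n\rho^{(2)}<0$.
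\end{proposition}

\begin{proof}
Multiply $F$ by $n-407$ closed orientable surfaces of genus two. Their fundamental groups
embed in right-angled Artin groups. By the product formula \cite[Theorem 3.96]{Lueck}, the
$L^2$-torsion of the product is $(-2)^{n-407}\,r\log p$. Its sign is $(-1)^{n+1}$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AP} K. Adiprasito, Z. Pat\'akov\'a, \emph{A higher-dimensional version of F\'ary's
theorem}, arXiv:2404.12265.

\bibitem{Agol} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).

\bibitem{ADOS} G. Avramidi, M. W. Davis, B. Okun, K. Schreve, \emph{The action dimension of
right-angled Artin groups}, Bull. Lond. Math. Soc. 48 (2016).

\bibitem{AOS1} G. Avramidi, B. Okun, K. Schreve, \emph{Mod $p$ and torsion homology growth
in nonpositive curvature}, Invent. Math. 226 (2021).

\bibitem{AOS2} G. Avramidi, B. Okun, K. Schreve, \emph{Edge subdivisions and the
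$L^2$-homology of right-angled Coxeter groups}, arXiv:2411.08009.

\bibitem{BL} A. Bartels, W. L\"uck, \emph{The Borel conjecture for hyperbolic and
CAT(0)-groups}, Ann. of Math. 175 (2012).

\bibitem{BB} M. Bestvina, N. Brady, \emph{Morse theory and finiteness properties of groups},
Invent. Math. 129 (1997).

\bibitem{BHMS} M. R. Bridson, J. Howie, C. F. Miller III, H. Short, \emph{On the finite
presentation of subdirect products and the nature of residually free groups}, Amer. J.
Math. 135 (2013).

\bibitem{BFKM} D. Burghelea, L. Friedlander, T. Kappeler, P. McDonald, \emph{Analytic and
Reidemeister torsion for representations in finite type Hilbert modules}, Geom. Funct.
Anal. 6 (1996).

\bibitem{Choi} S. Choi, \emph{Singer vanishing and Gal's conjecture}, arXiv:2612.19833.

\bibitem{Davis} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton
University Press, 2008.

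\bibitem{DL} M. W. Davis, I. J. Leary, \emph{The $\ell^2$-cohomology of Artin groups},
J. London Math. Soc. 68 (2003).

\bibitem{DO} M. W. Davis, B. Okun, \emph{Vanishing theorems and conjectures for the
$\ell^2$-homology of right-angled Coxeter groups}, Geom. Topol. 5 (2001).

\bibitem{Farrell} F. T. Farrell, \emph{The obstruction to fibering a manifold over a
circle}, Indiana Univ. Math. J. 21 (1971).

\bibitem{Fisher} S. P. Fisher, \emph{Improved algebraic fibrings}, arXiv:2112.00397.

\bibitem{Friedl} S. Friedl, \emph{Reidemeister torsion, the Thurston norm and Harvey's
invariants}, Pacific J. Math. 230 (2007).

\bibitem{Harvey} S. L. Harvey, \emph{Higher-order polynomial invariants of $3$-manifolds
giving lower bounds for the Thurston norm}, Topology 44 (2005).

\bibitem{HS} E. Hess, T. Schick, \emph{$L^2$-torsion of hyperbolic manifolds}, Manuscripta
Math. 97 (1998).

\bibitem{HM} M. W. Hirsch, B. Mazur, \emph{Smoothings of piecewise linear manifolds}, Ann.
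of Math. Studies 80, 1974.

\bibitem{Jaikin} A. Jaikin-Zapirain, \emph{The universality of Hughes-free division rings},
Selecta Math. 27 (2021).

\bibitem{Kielak} D. Kielak, \emph{Residually finite rationally solvable groups and virtual
fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem{LOS} P. Linnell, B. Okun, T. Schick, \emph{The strong Atiyah conjecture for
right-angled Artin and Coxeter groups}, Geom. Dedicata 158 (2012).

\bibitem{Lott} J. Lott, \emph{Heat kernels on covering spaces and topological invariants},
J. Differential Geom. 35 (1992).

\bibitem{Lueck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and
$K$-theory}, Springer, 2002.

\bibitem{LS} W. L\"uck, T. Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite
volume}, Geom. Funct. Anal. 9 (1999).

\bibitem{Mathai} V. Mathai, \emph{$L^2$-analytic torsion}, J. Funct. Anal. 107 (1992).

\bibitem{Moody} J. A. Moody, \emph{Brauer induction for $G_0$ of certain infinite groups},
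J. Algebra 122 (1989).

\bibitem{Munkres} J. R. Munkres, \emph{Elementary differential topology}, Ann. of Math.
Studies 54, 1966.

\bibitem{Olbrich} M. Olbrich, \emph{$L^2$-invariants of locally symmetric spaces}, Doc.
Math. 7 (2002).

\bibitem{Schreve} K. Schreve, \emph{The strong Atiyah conjecture for virtually cocompact
special groups}, Math. Ann. 359 (2014).

\bibitem{Siebenmann} L. C. Siebenmann, \emph{A total Whitehead torsion obstruction to
fibering over the circle}, Comment. Math. Helv. 45 (1970).

\bibitem{Volodin} V. D. Volodin, \emph{Cubic realizations of flag nestohedra and a proof of
Gal's conjecture for them}, Russian Math. Surveys 65 (2010).

\bibitem{Weber} C. Weber, \emph{Plongements de poly\`edres dans le domaine m\'etastable},
Comment. Math. Helv. 42 (1967).

\end{thebibliography}

\end{document}
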